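\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\rad}{\operatorname{rad}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Diophantine consequences of a Kakeya problem]{Diophantine consequences of the \\ discrete Kakeya problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain's discrete Kakeya conjecture says that a set of integers containing an arithmetic progression of length $N^\eta$ with each of the gap lengths $1,\dots,N$ has at least $N^{1-o(1)}$ elements. It follows from the arithmetic Kakeya conjecture of Katz and Tao, and also from Montgomery's conjecture on Dirichlet polynomials. Our main result is that it implies a uniform bound for integer points on arbitrary varieties: up to an arbitrarily small power, a system of polynomial equations has no more solutions in a box than its linearisation does.

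We deduce that each of these three conjectures implies the $\ell$-torsion conjecture for class groups, the upper bound in the weak form of Malle's conjecture over $\Q$, Hypothesis $K^*$ in Waring's problem, and the bound $X^{o(1)}$ for the number of exceptional $abc$ triples up to $X$. The link is an unconditional construction which turns an excess of integer points into a small set containing progressions with many gap lengths.
\end{abstract}

\maketitle

\section{Arithmetic progressions and Kakeya problems}

The Kakeya problem asks how small a set can be if it contains a line segment in every direction. It has long been fruitful to replace the segments by arithmetic progressions. By an \emph{arithmetic progression (AP) of length $k$} and \emph{gap length} $\Delta\neq0$ we mean a set $\{a+i\Delta: 0\le i<k\}$. Fraser, Saito and Yu \cite{FSY} asked whether a subset of $\R^d$ which contains arbitrarily long approximate APs in every direction must have full Assouad dimension. Saito \cite{Saito} showed that it need not. The question stays difficult if the progressions are exact and one counts their gap lengths, and this is the version considered here.

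Let $F_k(N)$ be the least size of a set of integers which contains an AP of length $k$ and gap length $\Delta$ for every $\Delta\in\{1,\dots,N\}$. The \emph{arithmetic Kakeya conjecture} of Katz and Tao, in the form given by Green and Ruzsa \cite{GR}, is that
\begin{equation}\label{AK}
\lim_{k\to\infty}\ \liminf_{N\to\infty}\ \frac{\log F_k(N)}{\log N}=1 .
\end{equation}
The work of Katz and Tao \cite{KT} shows that the limit is at least $1/1.676$; see \cite{GR,Tao}. Since $F_k(N)$ is non-decreasing in $k$, \eqref{AK} implies the following older statement, which goes back to Bourgain \cite{B1,B2}.

\begin{conj}\label{K}
For every $\eta>0$,
\[
\liminf_{N\to\infty}\ \frac{\log F_{\lceil N^\eta\rceil}(N)}{\log N}\ \ge\ 1 .
\]
\end{conj}

Bourgain showed that Conjecture \ref{K} follows from Montgomery's conjecture on Dirichlet polynomials, and that it implies the Kakeya conjecture for box dimension. The Euclidean problem has since been solved in $\R^3$ by Wang and Zahl \cite{WZ}, and solutions in higher dimensions have been announced, see \cite{OA,Ku}. As far as we know, Conjecture \ref{K} remains open.

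The aim of this paper is to show that Conjecture \ref{K} contains much more than the Euclidean problem. We prove that it controls the number of integer points on every algebraic variety, and that it implies several central conjectures of number theory which were not, to our knowledge, known to be connected with it. We do not prove Conjecture \ref{K}, and so the number-theoretic conclusions are conditional. Read in the other direction, our results say that a counterexample to any one of these conclusions would disprove Conjecture \ref{K}, the arithmetic Kakeya conjecture and Montgomery's conjecture together.

We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$ for a constant $C$ whose dependencies are indicated, and $X\asymp Y$ if $X\ll Y\ll X$. The product of the primes dividing $n$ is $\rad(n)$, and their number is $\omega(n)$. A \emph{convex body} is compact, convex, symmetric about the origin, and has non-empty interior.

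\section{Results for integer points}

Let $f\colon\R^n\to\C^r$ be a polynomial map and let $B\subset\R^n$ be a convex body. For a solution $y$ of $f(y)=0$ put
\[
\tau(y)=\#\{z\in B\cap\Z^n \ :\ Df(y)\,z=0\}.
\]
This is the number of integer \emph{tangent vectors} at $y$ which lie in $B$, and it is at least $1$. Define
\[
\Sigma(f,B)=\sum_{y\in B\cap\Z^n,\ f(y)=0}\ \frac1{\tau(y)} .
\]
Our main theorem is the following.

\begin{thm}\label{main}
Assume Conjecture \ref{K}. For all integers $n,e\ge1$ and all $\epsilon>0$ there is a constant $C$ such that
\[
\Sigma(f,B)\ \le\ C\,|B\cap\Z^n|^{\epsilon}
\]
for every convex body $B\subset\R^n$ and every polynomial map $f$ on $\R^n$ of degree at most $e$.
\end{thm}

The proof is in Section \ref{proofmain}. The constant does not depend on the coefficients of $f$, and no smoothness is assumed. The theorem says that there are at most $CT|B\cap\Z^n|^\epsilon$ solutions with $\tau(y)\le T$, so it reduces a non-linear counting problem to a linear one. The factor $|B\cap \Z^n|^\epsilon$ cannot be removed. Indeed, if $c$ is a product of distinct primes congruent to $1$ modulo $4$, then the circle $y_1^2+y_2^2=c$ has $2^{\omega(c)+2}$ integer points, and each has $\tau(y)=3$ for $B=[-\sqrt c,\sqrt c]^2$.

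Over a function field the corresponding principle is familiar. There the solutions of bounded degree form a variety, whose dimension is at most that of its tangent spaces. Sawin \cite{Sawin} uses calculations of this kind in Waring's problem over $\mathbb F_q[T]$, and Peyre \cite{Peyre} introduced the shape of the tangent lattice into the study of rational points over number fields. Theorem \ref{main} shows that a Kakeya estimate can stand in for the missing geometry over $\Z$.

Our first application is to number fields, which we regard as subfields of $\C$. We write $\Delta_K$ for the absolute value of the discriminant of $K$.

\begin{thm}\label{fields}
Assume Conjecture \ref{K}, and fix $m\ge2$ and $\epsilon>0$. For every squarefree $q\ge 1$, the number of number fields of degree $m$ which are unramified at all primes not dividing $q$ is $O_{m,\epsilon}(q^\epsilon)$.
\end{thm}

For a transitive group $G\le S_m$, let $a(G)$ be the least value of $m-\#\{\text{cycles of }g\}$ over the non-identity elements $g\in G$.

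\begin{cor}\label{fieldcor}
Assume Conjecture \ref{K}, and fix $m,\ell\ge2$ and $\epsilon>0$.
\begin{enumerate}[\upshape(i)]
\item There are $O_{m,\epsilon}(\Delta^\epsilon)$ fields $K$ of degree $m$ with $\Delta_K=\Delta$, and so $O_{m,\epsilon}(X^{1+\epsilon})$ with $\Delta_K\le X$.
\item There are $O_{m,\epsilon}(X^{1/a(G)+\epsilon})$ fields $K$ of degree $m$ with $\Delta_K\le X$ whose Galois closure has group $G\le S_m$.
\item The $\ell$-torsion in the class group of any field $K$ of degree $m$ satisfies $|\mathrm{Cl}_K[\ell]|\ll_{m,\ell,\epsilon}\Delta_K^\epsilon$.
\end{enumerate}
\end{cor}

Both statements are proved in Section \ref{prooffields}. The three parts of the corollary are the discriminant multiplicity conjecture, the upper bound in the weak form of Malle's conjecture \cite{Malle}, and the $\ell$-torsion conjecture. We refer to \cite{PTW} for their history and the known implications between them. For comparison, Lemke Oliver and Thorne \cite{LT} bound the number of fields of degree $m$ with $\Delta_K\le X$ by $X^{O((\log m)^2)}$. In (iii), the generalised Riemann hypothesis gives the exponent $\frac12-\frac1{2\ell(m-1)}+\epsilon$, by work of Ellenberg and Venkatesh \cite{EV}.

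The second application is an averaged form of the $abc$ conjecture, of the kind asked for by Mazur \cite{Mazur}.

\begin{thm}\label{abc}
Assume Conjecture \ref{K} and fix $\epsilon>0$. For $X,T\ge1$, the number of triples of coprime positive integers with $a+b=c\le X$ and $\rad(abc)\le Tc$ is $O_\epsilon(TX^\epsilon)$.
\end{thm}

The proof is in Section \ref{proofabc}. The unconditional bounds known to us for $T=1$ are fixed positive powers of $X$, see \cite{BLT}.

The third application is Hypothesis $K^*$, which originates with Hardy and Littlewood.

\begin{thm}\label{waring}
Assume Conjecture \ref{K}, and fix $d\ge2$ and $\epsilon>0$. The number of solutions of
\begin{equation}\label{diag}
x_1^d+\dots+x_d^d=x_{d+1}^d+\dots+x_{2d}^d
\end{equation}
in positive integers $x_i\le M$ is $O_{d,\epsilon}(M^{d+\epsilon})$.
\end{thm}

The proof is in Section \ref{proofwaring}. By the classical argument of Hardy and Littlewood, this estimate gives the asymptotic formula in Waring's problem for $2d+1$ or more $d$-th powers, and shows that every large integer is a sum of at most $4d$ of them; see \cite{VW}. Unconditionally, Br\"udern and Wooley \cite{BW} need $d\log d+O(d)$ powers for the latter. For $d=3$, Hooley \cite{Hooley} and Heath-Brown \cite{HB} proved the estimate assuming the Riemann hypothesis and standard analytic properties for certain Hasse--Weil $L$-functions.

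\subsection{A related conjecture on Dirichlet polynomials}

We use Montgomery's conjecture in the form given by Bourgain \cite{B1}; see also \cite{Wolff}.

\begin{conj}\label{Mont}
For every $\epsilon>0$, all $Y\ge1$, all coefficients with $|c_n|\le1$ and all measurable $E\subset[0,Y^2]$,
\[
\int_E\Big|\sum_{Y<n\le 2Y}c_nn^{it}\Big|^2dt\ \ll_\epsilon\ Y^{1+\epsilon}\,(Y+|E|).
\]
\end{conj}

All of the results above hold with this conjecture as the hypothesis, because of the next lemma. It is due to Bourgain \cite{B1,B2}, and we include a proof for completeness.

\begin{lma}
Conjecture \ref{Mont} implies Conjecture \ref{K}.
\end{lma}

\begin{proof}
We may take $\eta\le1/4$ and $N$ large. Put $k=\lceil N^\eta\rceil$, and let $A\subset \Z$ contain $\{a_j+jl:0\le l<k\}$ for each $j\le N$. Replace $A$ by the set of integers in $[0,2kN)$ which are congruent modulo $kN$ to an element of $A$. This at most doubles its size, and allows us to assume $0\le a_j<kN$. Put
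\[
H=\lfloor N/(100k)\rfloor,\qquad Y=HN/2,\qquad E=2\pi HA+[0,N/10]\subset[0,Y^2].
\]
For $N/2<j<N$ let $t_j=2\pi Ha_j$ and $D_j(t)=\sum_{0\le u<H}(jH+u)^{i(t-t_j)}$. Suppose that $t-t_j=2\pi Hjl+s$ with $0\le l<k$ and $0\le s\le N/10$. Then $t\in E$, and
\[
\Big|(t-t_j)\log\Big(1+\frac u{jH}\Big)-2\pi lu\Big|\le \frac sj+\frac{\pi Hk}{j}\le\frac13 ,
\]
so $|D_j(t)|\ge H/2$. Hence $\sum_j\int_E|D_j|^2\gg N\cdot H^2\cdot kN\asymp kY^2$. Apply Conjecture \ref{Mont} to $\sum_j\pm D_j$ and average over the signs. This gives $kY^2\ll Y^{1+\epsilon}(Y+N|A|)$. If $\epsilon<\eta/2$ the first term on the right is negligible, and so $|A|\gg kY^{1-\epsilon}/N\gg N^{1-2\epsilon}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

We begin with two standard facts from the geometry of numbers.

\begin{lma}\label{geom}
Let $B\subset\R^n$ be a convex body, and let $\|\cdot\|$ be the norm with unit ball $B$.
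\begin{enumerate}[\upshape(a)]
\item If $\Gamma$ is a subgroup of $\Z^n$ and $\lambda\ge1$, then $|\lambda B\cap\Gamma|\le(4\lambda+1)^n|B\cap\Gamma|$.
\item There is a basis $w_1,\dots,w_n$ of $\Z^n$ such that $\|\sum x_iw_i\|\asymp_n\max_i|x_i|\,\|w_i\|$ for all $x\in\R^n$.
\end{enumerate}
\end{lma}

\begin{proof}
By comparing volumes, $\lambda B$ is covered by at most $(4\lambda+1)^n$ translates of $\frac12B$. Two points of $\Gamma$ in one translate differ by an element of $B\cap\Gamma$, which gives (a). For (b), use John's theorem to replace the norm by a Euclidean one, and take a Minkowski reduced basis; see \cite[Chapter 3]{TV}.
\end{proof}

Let $F^*_k(N)$ be the least size of a set of integers containing APs of length $k$ with $N$ different gap lengths. Green and Ruzsa \cite[Proposition 2.1]{GR} proved that
\begin{equation}\label{GRprop}
F_k(N)\ll k^3(\log N)\,F^*_k(N)\qquad (k,N\ge2)
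\end{equation}
with an absolute constant. Applying this with length $\lceil N^\eta\rceil$ and using monotonicity in $k$, we see that Conjecture \ref{K} implies
\begin{equation}\label{Kstar}
F_k^*(N)\gg_\eta N^{1-5\eta}\qquad\text{whenever } k\ge N^\eta .
\end{equation}

The next proposition is unconditional, and is the heart of the paper. Quadratic maps are a known source of small Kakeya sets in finite fields and rings \cite{MT,GR}. Here we use the graph of a quadratic map over $\Z$, and the zeros of the map supply the directions.

\begin{prop}\label{construction}
Let $f\colon \R^n\to\C^r$ have degree at most $2$, let $B\subset\R^n$ be a convex body, and put $P=|B\cap\Z^n|$. If $\Sigma(f,B)>0$, then there is an integer $N$ with
\[
9^{-n}P\,\Sigma(f,B)\le N\le P^2
\]
such that $F^*_k(N)\le k(4k+1)^nP$ for every $k\ge2$.
\end{prop}

\begin{proof}
Write $f=f_2+f_1+f_0$, where $f_i$ is homogeneous of degree $i$, and put $\tilde f(t,w)=f_2(w)+tf_1(w)+t^2f_0$. Expanding in powers of $t$ gives
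\begin{equation}\label{expand}
\tilde f(t,x+ty)=f_2(x)+t\,Df(y)x+t^2f(y).
\end{equation}
Consider the set
\[
A=\big\{(t,w,\tilde f(t,w))\ :\ t\in\{0,\dots,k-1\},\ w\in kB\cap\Z^n\big\}\subset\Z\times\Z^n\times\C^r .
\]
By Lemma \ref{geom}(a), $|A|\le k(4k+1)^nP$. Let $x,y\in B\cap\Z^n$ with $f(y)=0$. The last term in \eqref{expand} vanishes, and so $A$ contains the progression
\[
\big(0,\,x,\,f_2(x)\big)+t\,\big(1,\,y,\,Df(y)x\big),\qquad 0\le t<k .
\]
Let $N$ be the number of distinct differences $(1,y,Df(y)x)$ which arise. Clearly $N\le P^2$. For fixed $y$, two values of $x$ with the same image under $Df(y)$ differ by an integer tangent vector in $2B$. By Lemma \ref{geom}(a) there are at most $9^n\tau(y)$ such vectors. Therefore $y$ contributes at least $9^{-n}P/\tau(y)$ differences, and summing over $y$ gives the lower bound for $N$.

The group generated by $A$ is finitely generated and torsion free, so it has a homomorphism to $\Z$ which is injective on these $N$ differences. After adding a large multiple of the first coordinate to the homomorphism, their images are also positive. The image of $A$ then shows that $F_k^*(N)\le|A|$.
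\end{proof}

We now prove Theorem \ref{main}. Suppose first that $e\le2$. Take $k=\lceil P^{2\eta}\rceil+1\ge N^\eta$ in Proposition \ref{construction}. By \eqref{Kstar},
\[
P\,\Sigma(f,B)\ \ll_n\ N\ \ll_{n,\eta}\ N^{5\eta}k^{n+1}P\ \ll_{n,\eta}\ P^{1+(2n+12)\eta},
\]
and it suffices to choose $\eta$ small.

Now let $e$ be arbitrary. We change coordinates so that the basis in Lemma \ref{geom}(b) is the standard one. There are then integers $M_j\ge0$ such that the set $\Pi=\{y\in\Z^n:|y_j|\le M_j\text{ for all }j\}$ satisfies
\[
B\cap\Z^n\subset\Pi\subset C_nB
\]
for a constant $C_n$. By Lemma \ref{geom}(a) we have $|\Pi|\ll_nP$, and the number of tangent vectors at $y$ lying in $\Pi$ is $O_n(\tau(y))$.

Introduce a variable $Y_I$ for each multi-index $I$ with $1\le|I|\le e$. Let $g(Y)=0$ be the quadratic system consisting of the equations $Y_{I+J}=Y_IY_J$ for $|I+J|\le e$, together with the affine equations obtained from $f(y)=0$ by replacing each monomial $y^I$ by $Y_I$. Let $B'$ be the box $|Y_I|\le M^I+\frac12$, where $M^I=\prod_jM_j^{I_j}$. It contains at most $|\Pi|^{O_{n,e}(1)}$ integer points.

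Each zero $y\in B\cap\Z^n$ of $f$ gives a zero $Y=(y^I)_I\in B'$ of $g$, and different $y$ give different $Y$. An integer tangent vector $Z\in B'$ at $Y$ is determined by the vector $z\in\Pi$ of its coordinates with $|I|=1$, since the first group of equations forces $Z_I$ to be the derivative of $y^I$ in the direction $z$. The second group then says that $Df(y)z=0$. So there are $O_n(\tau(y))$ such vectors $Z$, and
\[
\Sigma(f,B)\ll_n\Sigma(g,B').
\]
The theorem follows from the quadratic case, applied with a smaller $\epsilon$. \qed

\section{Proof of Theorem \ref{fields}}\label{prooffields}

The Galois closure of a field of degree $m$ has degree at most $m!$, ramifies at the same primes, and has $O_m(1)$ subfields. It therefore suffices to count Galois fields $K$ of degree $m$ which are unramified outside $q$. We shall encode each of them by many integer points on one variety, and show that the number of tangent vectors at each point is not much larger than the number of points. In this section implied constants depend only on $m$ and $\epsilon$. We often use that $C^{\omega(q)}\ll_{C,\epsilon} q^\epsilon$ for any constant $C$.

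Let $\OO$ be the ring of integers of $K$. For a prime ideal $\p$ above $p$, let $v_\p$ be the valuation, $\OO_\p\subset K$ the localisation, and $e_p$ the ramification index, which divides $m$. We need two standard facts about the different $\mathfrak d$, for which see \cite[Chapter III, \S2]{Neu}. First,
\begin{equation}\label{different}
v_\p(\mathfrak d)\le e_p-1+v_\p(e_p).
\end{equation}
In particular $\mathfrak d$ divides $mq$, so $\Delta_K\le(mq)^m$. Second, $\mathfrak d$ annihilates the module of differentials $\Omega=\Omega_{\OO/\Z}$. We also note that $\Omega\otimes\OO_\p$ is generated by $d\pi$ for any $\pi\in\OO$ with $v_\p(\pi)=1$. This follows from Nakayama's lemma, because the finite field $\OO/\p$ has no non-zero differentials.

\subsection{The variety}

Let $\rr$ be the product of the prime ideals dividing $q$. Then
\[
\rr^m=r\OO,\qquad\text{where } r=\prod_{p\mid q}p^{m/e_p},
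\]
and $\rr$ has index $r$ in $\OO$. Identify $K\otimes\C$ with the algebra $\C^m$, and let $\|\cdot\|$ be the maximum norm. Non-zero elements of $\OO$ have norm at least $1$. By Lemma \ref{geom}(b) there are powers of two $1\le L_1\le\dots\le L_m$ and a group isomorphism $g_0\colon\Z^m\to\OO$ such that
\[
\|g_0x\|\asymp|x|_L:=\max_i|x_i|L_i\qquad(x\in\R^m).
\]
Comparing volumes gives $L_1\cdots L_m\asymp\Delta_K^{1/2}\ll q^{m/2}$. As $K$ varies, there are $O(q^\epsilon)$ possibilities for $r$ and $L=(L_i)$. From now on we fix these data, and count only the fields which share them. Put
\[
R=C_0q^{m+2},\qquad U=\prod_{i<j}\frac{L_j}{L_i},\qquad W=\frac{R^m}{rL_1\cdots L_m},
\]
where $C_0$ is large in terms of $m$.

Our unknowns are a bilinear map $\mu\colon\R^m\times\R^m\to\R^m$ and two vectors $a,b\in\R^m$, so there are $m^3+2m$ of them. Define $a^{[1]}=a$ and $a^{[i+1]}=\mu(a^{[i]},a)$. The system $f(\mu,a,b)=0$ is
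\begin{equation}\label{system}
\mu(\mu(x,y),z)=\mu(x,\mu(y,z)),\qquad a^{[m]}=rb,
\end{equation}
where $x,y,z$ range over the standard basis. Let $B$ be the convex body given by
\[
|\mu(x,y)|_L\le C_1|x|_L|y|_L\ \ (x,y\in\R^m),\qquad |a|_L\le C_1R,\qquad|b|_L\le C_1R^m,
\]
where $C_1$ is large in terms of $m$. It contains at most $(2q)^{O(1)}$ integer points, so Theorem \ref{main} gives
\begin{equation}\label{sigmafields}
\Sigma(f,B)\ll q^\epsilon .
\end{equation}

\subsection{Counting points}

Fix $K$. A \emph{frame} is an isomorphism $g=g_0u\colon\Z^m\to\OO$, where $u$ is an upper triangular integer matrix with ones on the diagonal and $|u_{ij}|\le L_j/L_i$ for $i<j$. There are at least $U$ frames. The matrix $u-1$ is nilpotent and has operator norm at most $m$ with respect to $|\cdot|_L$. Hence $u$ and $u^{-1}$ have norm $O(1)$, and $\|gx\|\asymp|x|_L$ for every frame.

Call $\alpha\in\rr$ \emph{good} if $\|\alpha\|\le R$ and $v_\p(\alpha)=1$ for all $\p\mid q$. The ideal $\rr$ is a union of $q^{2m}/r$ cosets of $q^2\OO$. The condition on valuations depends only on the coset, and holds for a proportion $\prod_{\p\mid q}(1-|\OO/\p|^{-1})\ge2^{-m\omega(q)}$ of them. Since $R$ exceeds a large multiple of $q^2L_m$, each coset contains $\asymp\prod_iR/(q^2L_i)$ elements of norm at most $R$. So there are $\gg q^{-\epsilon}W$ good elements. In the same way,
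\begin{equation}\label{countr}
\#\{\xi\in\rr:\|\xi\|\le CR\}\ll_C W\qquad (C\ge1).
\end{equation}

If $\alpha$ is good, then $\beta=\alpha^m/r$ lies in $\OO$ and has $v_\p(\beta)=0$ for all $\p\mid q$. A frame $g$ and a good $\alpha$ give the integer solution
\begin{equation}\label{point}
\mu(x,y)=g^{-1}(gx\cdot gy),\qquad a=g^{-1}\alpha,\qquad b=g^{-1}\beta
\end{equation}
of \eqref{system}, and this solution lies in $B$. The map $\mu$ determines the ring $\OO$ up to isomorphism, and so determines the Galois field $K$. It also determines $g$ up to one of the $m$ automorphisms of $K$, after which $a$ determines $\alpha$. Thus each field gives $\gg q^{-\epsilon}UW$ solutions, and different fields give different solutions.

\subsection{Counting tangent vectors}

\begin{lma}\label{tangent}
Each solution \eqref{point} has $\tau(\mu,a,b)\ll UW$.
\end{lma}

\begin{proof}
Take an integer tangent vector in $B$ and transport it to $\OO$ by $g$. We obtain a $\Z$-bilinear map $\phi\colon\OO\times\OO\to\OO$ of norm $O(1)$, and elements $\dot\alpha,\dot\beta\in\OO$ with $\|\dot\alpha\|\ll R$. Let $\iota$ be a symbol with $\iota^2=0$. Tangency means that the product $x*y=xy+\iota\phi(x,y)$ is associative, and that the $m$-th power of $\alpha+\iota\dot\alpha$ for this product is $r(\beta+\iota\dot\beta)$. Associativity reads
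\begin{equation}\label{cocycle}
x\phi(y,z)-\phi(xy,z)+\phi(x,yz)-\phi(x,y)z=0 .
\end{equation}

Extend $\phi$ to $\C^m$, let $1_1,\dots,1_m$ be the coordinate idempotents, and define $\psi(y)=\sum_i1_i\,\phi(1_i,y)$. This is a linear map of norm $O(1)$. Put $x=1_i$ in \eqref{cocycle}, multiply by $1_i$ and sum over $i$. The result is
\begin{equation}\label{coboundary}
\phi(y,z)=y\psi(z)+\psi(y)z-\psi(yz).
\end{equation}
The algebra $\C^m$ has no non-zero derivations, so $\psi$ is the only solution of \eqref{coboundary}. This is a linear system defined over $\Q$, and therefore $\psi$ maps $K$ to $K$.

By \eqref{coboundary}, the map $1+\iota\psi$ carries the product $*$ to the ordinary product. Put
\[
\xi=\dot\alpha+\psi(\alpha),\qquad\zeta=\dot\beta+\psi(\beta).
\]
Then $(\alpha+\iota\xi)^m=r(\beta+\iota\zeta)$. Thus $m\alpha^{m-1}\xi=r\zeta$, or equivalently
\begin{equation}\label{logder}
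m\beta\xi=\alpha\zeta .
\end{equation}
The pair $(\psi,\xi)$ determines $\phi$, $\dot\alpha$ and $\dot\beta$. We claim that
\begin{equation}\label{claim}
m^2\psi(\OO)\subset\OO\qquad\text{and}\qquad m^2\xi\in\rr .
\end{equation}

We check this at each prime $\p$. Since $\phi$ is integral, \eqref{coboundary} shows that $\psi$ induces a derivation $\partial\colon\OO\to K/\OO_\p$, which factors through $\Omega\otimes\OO_\p$. Note that $\partial\alpha$ and $\partial\beta$ are the classes of $\xi$ and $\zeta$. There are three cases.

If $\p\nmid q$, then $\Omega\otimes\OO_\p=0$. So $\partial=0$, and both $\psi(\OO)$ and $\xi$ lie in $\OO_\p$.

If $\p\mid q$ and $\p\mid m$, then $v_\p(\mathfrak d)\le2v_\p(m)-1$ by \eqref{different}. As $\mathfrak d$ annihilates the image of $\partial$, both $m^2\psi(\OO)$ and $m^2\xi$ lie in $\p\OO_\p$.

Finally, suppose that $\p\mid q$ and $\p\nmid m$. Since $v_\p(\alpha)=1$, every value of $\partial$ is an $\OO_\p$-multiple of $\partial\alpha$. In particular $v_\p(\zeta)\ge\min\{v_\p(\xi),0\}$. As $m\beta$ is a unit at $\p$, \eqref{logder} gives
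\[
v_\p(\xi)=1+v_\p(\zeta)\ge1+\min\{v_\p(\xi),0\},
\]
which forces $v_\p(\xi)\ge1$. Hence $\partial\alpha=0$, so $\partial=0$ and $\psi(\OO)\subset\OO_\p$. This proves \eqref{claim}.

It follows that $g^{-1}(m^2\psi)g$ is an integer matrix whose $(i,j)$ entry is $O(L_j/L_i)$. The number of such matrices is $\ll\prod_{i,j}(1+L_j/L_i)\ll U$. Also $\|\xi\|\ll R$, so by \eqref{countr} there are $O(W)$ possibilities for $m^2\xi$.
\end{proof}

By the lemma, each field with the given $r$ and $L$ contributes $\gg q^{-\epsilon}$ to $\Sigma(f,B)$. By \eqref{sigmafields} there are $O(q^{2\epsilon})$ such fields. Summing over $r$ and $L$ completes the proof of Theorem \ref{fields}. \qed

\begin{proof}[Proof of Corollary \ref{fieldcor}]
For (i), take $q=\rad(\Delta)$. For (ii), a ramified prime $p>m$ is tamely ramified. The exponent of $p$ in $\Delta_K$ is then $m$ minus the number of cycles of a generator of inertia, and so is at least $a(G)$. Hence $\rad(\Delta_K)\le m!\,X^{1/a(G)}$, and we sum Theorem \ref{fields} over the squarefree $q$ in this range. For (iii), $|\mathrm{Cl}_K[\ell]|$ is the number of homomorphisms $\mathrm{Cl}_K\to\Z/\ell\Z$. By class field theory each one cuts out an unramified cyclic extension of $K$ of degree dividing $\ell$, and each extension arises at most $\ell$ times. These extensions have degree at most $\ell m$ over $\Q$ and are unramified outside $\rad(\Delta_K)$, so Theorem \ref{fields} applies.
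\end{proof}

\section{Proof of Theorem \ref{abc}}\label{proofabc}

We first describe a way of differentiating an integer, which is used again in the next section. Sorting primes by their exponents is a standard device in counting $abc$ triples \cite{BLT}, and the derivatives are close to those of Pasten \cite{Pasten}.

Fix a large integer $J$. For a positive integer $n$ and $1\le j\le J$, let $v_j$ be the product of the primes which divide $n$ exactly $j$ times. Then
\begin{equation}\label{decomp}
n=h\,v_1v_2^2\cdots v_J^J,
\end{equation}
where every prime dividing $h$ does so at least $J+1$ times. There are $O_J(X^{1/(J+1)})$ such $h$ up to $X$. Let $V_j$ be the power of two with $V_j/2<v_j\le V_j$, and call $(h,V_1,\dots,V_J)$ the \emph{type} of $n$. The integers up to $X$ have $O_J(X^{1/J})$ different types. Put
\[
\rho(n)=v_1\cdots v_J,\qquad \lambda_n(z)=\sum_{j=1}^J\frac{jz_j}{v_j}\quad(z\in\Z^J).
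\]
Then $\rho(n)$ divides $\rad(n)$. If \eqref{decomp} is regarded as a monomial in the $v_j$, its derivative in the direction $z$ is $n\lambda_n(z)$.

\begin{lma}\label{der}
If $z\in\Z^J$ and $|z_j|\le V_j$ for all $j$, then $\lambda_n(z)=O_J(1)$ and $\rho(n)\lambda_n(z)\in\Z$. Moreover, the value of $\lambda_n(z)$ modulo $1$ determines $z$ up to $O_J(1)$ possibilities.
\end{lma}

\begin{proof}
The first two claims are clear. The $v_j$ are pairwise coprime, so $\lambda_n(z)$ modulo $1$ determines each $jz_j$ modulo $v_j$. Since $|jz_j|\le2jv_j$, this leaves at most $4j+1$ choices for $z_j$.
\end{proof}

To prove Theorem \ref{abc}, fix the types of $a$, $b$ and $c$, which can be done in $O_J(X^{3/J})$ ways. Substituting \eqref{decomp} turns $a+b=c$ into a polynomial equation in $3J$ variables. We apply Theorem \ref{main} in the box where each variable is bounded by the corresponding $V_j$. It is enough to show that $\tau\ll_JT$ at each of the triples being counted. Their number is then $\ll_{J,\epsilon}TX^{3/J+\epsilon}$, and $J$ is at our disposal.

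We follow the proof of the Mason--Stothers theorem for polynomials. A tangent vector gives three numbers $\lambda_a,\lambda_b,\lambda_c$ with $a\lambda_a+b\lambda_b=c\lambda_c$. Together with $a+b=c$, this implies
\[
w:=ab(\lambda_a-\lambda_b)=ac(\lambda_a-\lambda_c)=bc(\lambda_c-\lambda_b).
\]
By Lemma \ref{der}, $w$ is an integer of size $O_J(ab)$, and it is divisible by each of the pairwise coprime integers $a/\rho(a)$, $b/\rho(b)$ and $c/\rho(c)$. Their product is at least $abc/\rad(abc)\ge ab/T$, so $w$ takes $O_J(T)$ values. Each value determines $\lambda_a-\lambda_b$ and $\lambda_a-\lambda_c$. Since $\lambda_a,\lambda_b,\lambda_c$ have pairwise coprime denominators, it determines each of them modulo $1$. By Lemma \ref{der} it determines the tangent vector up to $O_J(1)$ possibilities, as required. \qed

\section{Proof of Theorem \ref{waring}}\label{proofwaring}

A typical solution of \eqref{diag} should have about $M^d$ tangent vectors, and Theorem \ref{main} deals with such solutions directly. The difficulty is to count the solutions with many more. We shall see that their coordinates lie in a few short arithmetic progressions, and then use induction on scales.

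In this section $M\ge2$ is an integer, $\|x\|$ is the distance from $x$ to the nearest integer, and implied constants may depend on $d$ and on the auxiliary parameters $\epsilon$, $\delta$ and $J$. The first step is another application of Theorem \ref{main}.

\begin{lma}\label{fractions}
For every $\alpha\in[0,1]$, the number of pairs of coprime integers $(b,n)$ with
\[
1\le n\le M^d,\qquad\rad(n)\le M,\qquad|\alpha n-b|\le1/M
\]
is $O(M^\epsilon)$, uniformly in $\alpha$.
\end{lma}

\begin{proof}
Fix the type of $n$, in one of $O(M^{d/J})$ ways. Let $Q=M^{d+1}$ and $a=\lfloor\alpha Q\rfloor$. Each pair gives a solution $(v_1,\dots,v_J,b,c)$ of
\[
ah\,v_1v_2^2\cdots v_J^J-Qb-c=0
\]
in the box $|v_j|\le V_j$, $|b|\le2M^d$, $|c|\le2Q/M$. Let $(z,\dot b,\dot c)$ be an integer tangent vector in this box, and write $\lambda=\lambda_n(z)$. Then $an\lambda-Q\dot b=\dot c$. Since $an=Qb+c$, we get
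\[
b\lambda-\dot b=\frac{\dot c-c\lambda}{Q}=O(1/M).
\]
The left-hand side is an integer multiple of $1/\rho(n)$, and $\rho(n)\le M$, so it takes $O(1)$ values. Each value determines $\lambda$ modulo $1$, because $b$ is coprime to $\rho(n)$. By Lemma \ref{der} it determines $z$ up to $O(1)$ possibilities, and then $\dot b$ and $\dot c$ are determined as well. Thus $\tau=O(1)$. Theorem \ref{main} bounds the number of pairs by $O(M^{d/J+\epsilon})$, and we take $J$ large.
\end{proof}

For a finite set $S$ of positive integers, let $I(S)$ be the number of solutions of \eqref{diag} with all $x_i\in S$, and write $I(M)=I(\{1,\dots,M\})$. For $\alpha\in[0,1]$ put
\[
S_\alpha=\{1\le x\le M:\|\alpha x^{d-1}\|\le1/M\}.
\]
Let $U(\alpha)$ be the largest integer $U\ge1$ for which there is a positive integer $x_0$ with
\begin{equation}\label{Udef}
x_0\le M/U,\qquad\|\alpha x_0^{d-1}\|\le\frac1{MU^{d-1}} .
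\end{equation}
If there is no such $U$, then $S_\alpha$ is empty and we put $U(\alpha)=0$. Summing over $x_0$ shows that
\begin{equation}\label{Umeasure}
\operatorname{meas}\{\alpha\in[0,1]:U(\alpha)\ge U\}\le2U^{-d}\qquad(U\ge1).
\end{equation}

\begin{lma}\label{cover}
We have $I(S_\alpha)\ll M^\epsilon I(U(\alpha))$, uniformly in $\alpha$.
\end{lma}

\begin{proof}
For $x\in S_\alpha$ choose an integer $b'$ with $|\alpha x^{d-1}-b'|\le1/M$, and write $b'/x^{d-1}=b/n$ in lowest terms. The pair $(b,n)$ is counted by Lemma \ref{fractions}, so $S_\alpha$ splits into $O(M^\epsilon)$ classes according to this pair.

Fix one class, and let $x_0$ be the least positive integer with $n\mid x_0^{d-1}$. Each $x$ in the class satisfies $n\mid x^{d-1}$, and so $x=ux_0$ for an integer $u$. Moreover
\[
\|\alpha x_0^{d-1}\|\le x_0^{d-1}\Big|\alpha-\frac bn\Big|\le\frac1{Mu^{d-1}},
\]
so \eqref{Udef} holds with $U=u$. The class is therefore contained in the progression $\{ux_0:1\le u\le U(\alpha)\}$, and since \eqref{diag} is homogeneous it contains at most $I(U(\alpha))$ solutions. Finally, $I(S)^{1/2d}$ is the $L^{2d}[0,1]$ norm of $\beta\mapsto\sum_{x\in S}e^{2\pi i\beta x^d}$. The lemma follows from the triangle inequality, after adjusting $\epsilon$.
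\end{proof}

Now apply Theorem \ref{main} to \eqref{diag} with $B=[-M,M]^{2d}$. For a solution $x$ in positive integers, let
\[
E(x)=\{\alpha\in[0,1]:x_1,\dots,x_{2d}\in S_\alpha\}.
\]
Choose a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[-1,1]$ whose Fourier transform is supported in $[-1,1]$. By Poisson summation, $\sum_{z\in\Z}\chi(z/M)e^{2\pi i\beta z}$ is $O(M)$, and vanishes unless $\|\beta\|\le1/M$. The tangent equation is $\sum_j\pm x_j^{d-1}z_j=0$, and therefore
\begin{equation}\label{tauE}
\tau(x)\le\int_0^1\prod_{j=1}^{2d}\ \sum_{z\in\Z}\chi(z/M)e^{\pm2\pi i\alpha x_j^{d-1}z}\,d\alpha\ \ll\ M^{2d}\operatorname{meas}E(x).
\end{equation}

Let $\theta=\limsup_{M\to\infty}\log I(M)/\log M-d$. This is finite, and it is non-negative because of the diagonal solutions. Suppose that $\theta>0$, and fix $\delta$ with $0<\delta<\min\{1,\theta/d\}$. By \eqref{Umeasure}, the set $\mathfrak M=\{\alpha:U(\alpha)>M^{1-\delta}\}$ has measure at most $2M^{-d+d\delta}$. We split the solutions into two kinds.

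If $\operatorname{meas}E(x)\le3M^{-d+d\delta}$, then $\tau(x)\ll M^{d+d\delta}$ by \eqref{tauE}. By Theorem \ref{main} there are $O(M^{d+d\delta+\epsilon})$ solutions of this kind.

Every other solution has $\operatorname{meas}(E(x)\setminus\mathfrak M)\ge M^{-d}$. By Lemma \ref{cover} and \eqref{Umeasure}, the number of these is at most
\[
M^d\int_{[0,1]\setminus\mathfrak M}I(S_\alpha)\,d\alpha\ \ll\ M^{d+\epsilon}\sum_{U=2^j\le M^{1-\delta}}U^{-d}I(2U)\ \ll\ M^{d+(1-\delta)\theta+2\epsilon},
\]
where we used $I(2U)\ll U^{d+\theta+\epsilon}$ in the last step.

As $\epsilon$ is arbitrary, we conclude that $\theta\le\max\{d\delta,(1-\delta)\theta\}<\theta$. This contradiction shows that $\theta=0$. \qed

\section{Future work and open questions}\label{discussion}

Proposition \ref{construction} converts any lower bound for $F^*_k(N)$ into an upper bound for integer points. For example, the estimate of Katz and Tao gives unconditionally
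\[
\Sigma(f,B)\ll_n|B\cap\Z^n|^{0.676}
\]
for all quadratic systems. This is much too weak for our applications, which need an exponent close to $0$. It is natural to ask whether the connection also runs in the opposite direction.

\begin{ques}
Does the conclusion of Theorem \ref{main}, for all $n$ and $e$, imply Conjecture \ref{K}?
\end{ques}

The full arithmetic Kakeya conjecture \eqref{AK} allows $k$ to be kept fixed in Proposition \ref{construction}. Together with \eqref{GRprop}, it therefore implies that for each $\epsilon>0$ there is a constant $C_\epsilon$ with
\begin{equation}\label{uniform}
\Sigma(f,B)\le C_\epsilon^{\,n}\,|B\cap\Z^n|^\epsilon
\end{equation}
for every quadratic system in any number $n$ of variables. This is an arithmetic counterpart of B\'ezout's bound $2^n$ for the number of isolated solutions. It also gives a concrete place to look for a counterexample to \eqref{AK}, for instance among equations over number fields of large degree.

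\begin{ques}
Is there a sequence of quadratic systems, with $n\to\infty$, for which \eqref{uniform} fails?
\end{ques}

Finally, in Section \ref{proofwaring} we used the diagonal shape of the equation to handle the solutions with too many tangent vectors. In characteristic zero, the corresponding rational curves on a smooth projective variety (the non-free ones of a given degree) lie in a proper subvariety. An arithmetic version of this fact would greatly extend the reach of Theorem \ref{main}.

\begin{ques}
Does Conjecture \ref{K} imply that every smooth Fano variety over $\Q$ has $O(X^{1+\epsilon})$ rational points of anticanonical height at most $X$ outside a proper closed subset, which may depend on $\epsilon$?
\end{ques}

\end{document}
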